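\documentclass[a4paper,11pt,leqno]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rem}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{coroll}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}

\newcommand{\mc}{\mathcal}
\newcommand{\veps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\d{\partial}

\title{\large\bfseries NON-UNIQUENESS FOR QUASILINEAR WAVE EQUATIONS\\ BELOW THE H\"OLDER EXPONENT 1/2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsubsection*{Abstract}
{\small We prove that uniqueness fails for a class of scalar, strictly hyperbolic, quasilinear wave equations in two space dimensions, which contains the equation of timelike minimal surfaces (the Born--Infeld equation). For every $\alpha<1/2$ there are arbitrarily small, compactly supported Cauchy data which give rise to a continuum of solutions of class $\mc C^{1,\alpha}$. No force and no lower order term is added to the equation. Every one of these solutions is a strong limit of smooth solutions, so it conserves energy and momentum. The proof uses nonlinear geometric optics to build a self-similar chain of amplifiers, along which a signal descends from infinite frequency in finite time.}

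\subsubsection*{Keywords}
{\small Strictly hyperbolic equations, non-Lipschitz coefficients, non-uniqueness, timelike minimal surfaces, nonlinear geometric optics.}

\subsubsection*{MSC 2020}
{\small 35L72, 35A02, 35L15, 35B34, 35C20.}

\section{Introduction}

We study uniqueness in the Cauchy problem for the equation
\begin{equation}\label{eq:main}
\d_a\bigl(F(Q(u))\,\d^au\bigr)=0\,,\qquad Q(u):=|\nabla_xu|^2-(\d_tu)^2\,,
\end{equation}
in the strip $[0,1]\times\R^2$. Indices are raised with the Minkowski metric, and $F$ is a smooth real function, defined near $0$, such that
\begin{equation}\label{h:F}
F(0)\neq0\,,\qquad F'(0)\neq0\,.
\end{equation}
This is the Euler--Lagrange equation of a general Lorentz invariant Lagrangian depending on $du$, and it is strictly hyperbolic when $du$ is small. The main example is $F(Q)=(1+Q)^{-1/2}$, for which \eqref{eq:main} says that the graph of $u$ is a timelike minimal surface in $\R^{1+3}$.

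The difference $w$ of two solutions satisfies a linear strictly hyperbolic equation
\begin{equation}\label{eq:lin}
\d_a\bigl(A^{ab}(t,x)\,\d_bw\bigr)=0\,,
\end{equation}
whose coefficients are as regular as the gradients of the two solutions. So the classical energy estimate gives uniqueness when the gradients are Lipschitz continuous, and to go further one is led to operators with non-Lipschitz coefficients.

Their study began with Colombini, De Giorgi and Spagnolo \cite{CDGS}, who treated log-Lipschitz coefficients depending only on time. Colombini and Lerner \cite{CL} allowed dependence on all the variables. In both cases the energy estimate loses derivatives. The loss disappears under a Zygmund condition, as was shown by Tarama \cite{Ta} for coefficients depending on time, and by Colombini, Del Santo, Fanelli and M\'etivier \cite{CDFM}, in the space $H^{1/2}\times H^{-1/2}$, for coefficients depending also on $x$. Colombini and M\'etivier \cite{CM} gave a local theory for general operators with log-Lipschitz coefficients and applied it to nonlinear equations. Their result yields uniqueness for solutions of \eqref{eq:main} with log-Lipschitz gradient.

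For linear equations with H\"older coefficients uniqueness can fail, see Colombini, Jannelli and Spagnolo \cite{CJS}. But in such examples the coefficients, and a lower order term, are chosen freely. In \eqref{eq:lin} the coefficients come from solutions of a fixed equation, and this is a real constraint. For minimal surfaces, Ai, Ifrim and Tataru \cite{AIT} proved that smooth solutions continue as long as
\begin{equation}\label{eq:AIT}
\int\|du(t)\|^2_{B^{1/2}_{\infty,2}}\,dt<+\infty\,,
\end{equation}
a condition which asks for only half a derivative of the gradient. They also constructed rough Sobolev solutions with $du\in L^2_t\mc C^{1/2+}_x$, which are the unique limits of smooth solutions. See also Moschidis and Rodnianski \cite{MR}.

In the opposite direction, convex integration has produced non-unique solutions of some hyperbolic \emph{systems}. Chen, Vasseur and Yu \cite{CVY} obtained continuous solutions in one space dimension. Mao and Qu \cite{MQ1,MQ2} treated systems of elasticity with two wave speeds, in $\mc C^1$ or in $\mc C^{1,\alpha}$ with small $\alpha$. That method does not give limits of smooth solutions.

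It is then natural to ask whether a scalar equation such as \eqref{eq:main} can lose uniqueness by itself, at which regularity, and whether approximation by smooth solutions selects one solution. We prove that, \emph{for every $\alpha<1/2$, uniqueness fails in $\mc C^{1,\alpha}$, even among strong limits of smooth solutions}. The range of $\alpha$ reaches the exponent in \eqref{eq:AIT}, and goes beyond the Onsager exponent $1/3$. As a consequence, no estimate for the difference of two smooth solutions can depend only on their $\mc C^{1,\alpha}$ norms, whatever finite loss of derivatives is allowed. We are not aware of an earlier published example of non-uniqueness of $\mc C^1$ solutions of \eqref{eq:main} in the strictly hyperbolic regime. We make no claim for $\alpha\geq1/2$.

The mechanism is four-wave mixing. Two beams (the \emph{pumps}) of frequency $\lambda$ and slope $a$, crossing in a region of size $r$, amplify a third, weak beam (the \emph{signal}) and emit a fourth one. The gain is governed by $\lambda a^2r$. We use the emitted beam as the signal of the next crossing, and arrange that the frequency decreases geometrically along the chain. If $a=\lambda^{-\alpha}$, a fixed gain requires $r\sim\lambda^{2\alpha-1}$. These lengths are summable exactly when $\alpha<1/2$, and then infinitely many amplifiers fit in a finite time. The Cauchy data contain only the pumps, and the size of the signal is a free parameter.

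The proof has three steps. The first is the choice of a self-similar network of light rays without unwanted crossings or resonances. The second is the construction of formal solutions of any order on this network. Here the main point is that the signal is carried across three consecutive crossings by a compact positive operator, whose spectral radius can be prescribed. The third is the passage to exact solutions. The usual energy estimate is useless for this, since beams of arbitrarily high frequency are present at all times. We replace it by a weighted estimate in a polyhedral cone whose faces contain the limiting rays.

Several ideas are borrowed. We use the coherent multiphase geometric optics of Joly, M\'etivier and Rauch \cite{JMR2}, who also derived instabilities from resonance \cite{JMR1}. Correcting an expansion of high order to an exact solution follows Gu\`es \cite{Gu}, and our weight acts like Alinhac's ghost weight \cite{Al}. In fluid mechanics, self-similar instability as a source of non-uniqueness is due to Jia and \v Sver\'ak \cite{JS} and Vishik \cite{Vi}. Cascades from infinite frequency were used for the Navier--Stokes equations by Coiculescu and Palasek \cite{CP} and, through a limit of finite cascades, by Hou, Qin, Song and Zhang \cite{HQSZ}.

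\medbreak
The main theorem is stated in Section \ref{s:main}. Section \ref{s:tools} contains the network and the weighted estimate. Formal solutions are built in Section \ref{s:formal}, and exact ones in Section \ref{s:proof}. Section \ref{s:cons} gives the consequences for continuous dependence and for nonlinear electrodynamics.

\section{Basic definitions and main result}\label{s:main}

We write $z=(t,x)\in\R^{1+2}$, $\la z,z'\ra=-tt'+x\cdot x'$ and $\Box=\d^a\d_a$. The vector with components $\d^au$ is denoted by $\nabla u$, so that $Q(u)=\la\nabla u,\nabla u\ra$. Single bars denote Euclidean norms. For a vector $k$ we set
$$
\d_k:=k^a\d_a\,,\qquad \ell_k(z):=-\la k,z\ra\,.
$$
If $k$ is future directed and null, then $\ell_k$ is constant along $k$ and increases along every other future causal direction.

\begin{defin}
A \emph{weak solution} is a real function $u\in\mc C^1([0,1]\times\R^2)$ which satisfies \eqref{eq:main} in the sense of distributions in the interior of the strip. Its Cauchy data are $(u,\d_tu)_{|t=0}$.
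\end{defin}

For $\mc C^2$ functions with small gradient, \eqref{eq:main} is equivalent to
\begin{equation}\label{eq:P}
\mc P(u):=\Box u+H(Q(u))\,\d^au\,\d^bu\,\d_a\d_bu=0\,,\qquad H:=2F'/F\,.
\end{equation}
By \eqref{h:F}, $H_0:=H(0)\neq0$.

\begin{thm}\label{th:main}
Assume \eqref{h:F}, and let $0<\alpha<1/2$ and $\eta>0$. There exist compactly supported data $u_0\in\mc C^{1,\alpha}(\R^2)$ and $u_1\in\mc C^\alpha(\R^2)$, smooth outside the origin, and weak solutions $u^\zeta$, $\zeta\in[0,1]$, all having these data, such that:
\begin{itemize}
\item[(i)] $u^\zeta$ has compact support, $\|u^\zeta\|_{\mc C^{1,\alpha}([0,1]\times\R^2)}\leq\eta$, and $u^\zeta$ is of class $\mc C^2$ outside at most six light rays issuing from the origin;
\item[(ii)] $u^\zeta$ is the limit in $\mc C^{1,\alpha}([0,1]\times\R^2)$ of a sequence of $\mc C^\infty$ solutions of \eqref{eq:main};
\item[(iii)] if $\zeta\neq\zeta'$, then $u^\zeta$ and $u^{\zeta'}$ differ in every neighbourhood of the origin.
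\end{itemize}
\end{thm}

\begin{rem}
By (ii), every conservation law whose density and flux are continuous functions of $(z,u,du)$, and which holds for smooth solutions, holds for each $u^\zeta$. This applies to the local conservation of energy and momentum. So no entropy condition of this form distinguishes between the $u^\zeta$.
\end{rem}

From now on we fix a number $\nu$ such that
\begin{equation}\label{eq:nu}
\nu\geq3\,,\qquad \nu/2>(\nu+1)\,\alpha\,,\qquad\mbox{and we set}\quad\Lambda:=8^{\nu+1}\,.
\end{equation}

\section{Tools}\label{s:tools}

We first describe the resonances among four plane waves. Then we build the network which carries the solutions, and we prove an energy estimate adapted to it.

\subsection{Resonant quartets}

Let $p,q,k,k'$ be future null vectors with $p+q=k+k'$. Set $s_1:=-\la p,k\ra$, $s_2:=-\la q,k\ra$ and $s:=s_1+s_2$. Expanding $\la k',k'\ra=0$, we find
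\begin{equation}\label{eq:products}
\la p,q\ra=\la k,k'\ra=-s\,,\qquad\la p,k'\ra=-s_2\,,\qquad\la q,k'\ra=-s_1\,.
\end{equation}
We call $(p,q,k,k')$ a \emph{simple quartet} if $s_1,s_2>0$ and $s_1/s_2$ is irrational.

\begin{lemma}\label{l:quartet}
Any three vectors of a simple quartet are linearly independent. Every vector $\kappa$ of the lattice generated by the quartet with $\la\kappa,\kappa\ra=0$ is an integer multiple of one of the four vectors.
\end{lemma}

\begin{proof}
The four directions are distinct by \eqref{eq:products}, and a plane contains at most two null directions. For $\kappa=n_1p+n_2q+n_3k$ we have
$$
\la\kappa,\kappa\ra=-2\bigl(s_1n_1(n_2+n_3)+s_2n_2(n_1+n_3)\bigr)\,.
$$
This vanishes only if $n_1(n_2+n_3)=n_2(n_1+n_3)=0$. Then either two of the $n_i$ vanish, or $n_1=n_2=-n_3$, that is $\kappa=n_1k'$.
\end{proof}

\subsection{A self-similar network of light rays}

Take a basis of future null vectors $V_1,V_2,V_3$ with
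$$
\la V_1,V_2\ra=-1\,,\qquad\la V_1,V_3\ra=\la V_2,V_3\ra=-5\,,
$$
and set $V_{j+3}=V_j$ for $j\in\Z$. The \emph{vertices} of the network are
$$
Z_j:=2^jV_j+2^{j-1}V_{j-1}+2^{j-2}V_{j-2}\,.
$$
They are future timelike, $Z_{j+3}=8Z_j$, and $Z_j-Z_{j-1}$ is a positive multiple of $V_j$. The \emph{signal line} $L_j$ is the line through $Z_{j-1}$ and $Z_j$. It carries the wave vector $k_j$, where
$$
k_1=V_1\,,\quad k_2=V_2\,,\quad k_3=\mu V_3\,,\quad k_{j+3}=k_j/\Lambda\,,
$$
and $\mu>0$ is to be chosen.

Let $W_j:=k_j+k_{j+1}$, a timelike vector. For $j=1,2,3$, choose $f_j$ on the unit circle of the spacelike plane $W_j^\perp$, and define the future null vectors
$$
p_j:=\tfrac12\Bigl(W_j+\sqrt{-\la W_j,W_j\ra}\;f_j\Bigr)\,,\qquad q_j:=W_j-p_j\,.
$$
Extend them by $p_{j+3}=p_j/\Lambda$ and $q_{j+3}=q_j/\Lambda$. As $f_j$ runs over its circle, each of $p_j,q_j$ takes every null direction once. The \emph{pump lines} are
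$$
P_j^+:=Z_j+\R p_j\,,\qquad P_j^-:=Z_j+\R q_j\,,
$$
with wave vectors $p_j$ and $q_j$. Thus four lines are \emph{attached} to $Z_j$, namely $P_j^\pm$, $L_j$ and $L_{j+1}$. We say that $P_j^\pm$ and $L_j$ have index $j$.

Let $e_j$ be a unit vector orthogonal to $p_j$ and $q_j$, and put
$$
\mc V:=\{p_1,q_1,p_2,q_2,p_3,q_3\}\,,\qquad\tau(z):=\min_{p\in\mc V}\ell_p(z)\,.
$$
Finally, we call \emph{axes} the finitely many lines $\R k_j$, $\R p_j$, $\R q_j$.

\begin{prop}\label{p:net}
After a Lorentz transformation of the basis, $\mu$ and the $f_j$ can be chosen so that:
\begin{itemize}
\item[(a)] $(p_j,q_j,k_j,k_{j+1})$ is a simple quartet for all $j$;
\item[(b)] $e_{j-1},e_j,k_j$ are linearly independent for all $j$; in particular $\mc V$ spans $\R^3$;
\item[(c)] two lines of the network are disjoint unless they are attached to a common vertex, and no line of the network meets an axis;
\item[(d)] $\tau>0$ at the point where any pump line, or any $L_j$ with $j\equiv1\pmod3$, meets $\{t=0\}$.
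\end{itemize}
\end{prop}

\begin{proof}
We use the coordinates $(z_1,z_2,z_3)$ in the basis $V_1,V_2,V_3$. Then
$$
\ell_{V_1}=z_2+5z_3\,,\qquad\ell_{V_2}=z_1+5z_3\,,\qquad\ell_{V_3}=5(z_1+z_2)\,.
$$

We start with (d). The coordinates of a vertex are positive, with ratios at most $4$. The line through it with direction $V_1$ meets $\{\ell_{V_3}=0\}$ at $(-z_2,z_2,z_3)$, where both $\ell_{V_1}$ and $\ell_{V_2}$ are positive. The same holds for the direction $V_2$. Up to dilation there are only three vertices. So these inequalities persist if the plane is replaced by a nearby spacelike plane through the origin, and $V_1,V_2$ by nearby null directions in both their roles. A Lorentz transformation turns the new plane into $\{t=0\}$.

It is thus enough to make every pump direction close to that of $V_1$ or of $V_2$. For $j=1$ we can take $(p_1,q_1)$ close to $(V_1,V_2)$. For $j=2,3$ take $f_j$ orthogonal to $V_j$ and $V_{j+1}$. As $\mu\to0$, we have $p_2,q_2\to V_2/2$ and $p_3,q_3\to V_1/(2\Lambda)$. Hence, for a fixed small $\mu$, (d) holds on a non-empty open set of parameters $(f_1,f_2,f_3)$.

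We now show that (a), (b) and (c) hold for almost all parameters. For (a), $s_1+s_2$ does not depend on $f_j$, while $s_1$ is a non-constant analytic function of $f_j$. For (b), $e_j$ runs over the directions of $W_j^\perp$, a plane transversal to $k_j$, while $e_{j-1}$ is spacelike and does not depend on $f_j$.

For (c) there are countably many pairs to consider. Write them as $Z+\R V$ and $Z'+\R V'$, where $Z\neq Z'$ are vertices or the origin. There are three cases.

Suppose first that $V,V'$ are both signal directions. On $L_j$ the coordinates along $V_{j-1},V_{j-2}$ are $2^{j-1},2^{j-2}$. So $L_j$ misses the axes $\R k_i$, meets $L_i$ only if $|i-j|\leq1$, and contains no vertex other than $Z_{j-1},Z_j$.

Suppose next that $V$ is parallel to $p_j$ or $q_j$, and that the second line does not depend on $f_j$. That line does not contain $Z$: this was just seen if it has a signal direction, and it holds for almost every value of its parameter otherwise. Then the two lines meet only if $V$ lies in the plane spanned by $Z-Z'$ and $V'$, which excludes at most two values of $f_j$.

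Suppose finally that both $V,V'$ are parallel to $p_j$ or $q_j$. Then $Z-Z'$ is a non-zero multiple of $Z_j$, and the lines meet only if $\la Z_j,e_j\ra=0$. Since $Z_j$ is not parallel to $W_j$, this excludes two values of $f_j$.
\end{proof}

We now thicken the lines. Set $r_j:=2^j$. For small $\delta>0$ define
$$
\mc D_j:=Z_j+[-\delta,\delta]\,p_j+[-\delta,\delta]\,q_j+[-\delta,\delta]\,k_{j+1}\quad(j=1,2,3)\,,\qquad\mc D_{j+3}=8\,\mc D_j\,,
$$
and the \emph{tubes}
$$
\mc T(P_j^+):=\mc D_j+\R p_j\,,\qquad\mc T(P_j^-):=\mc D_j+\R q_j\,,\qquad
\mc T(L_j):=(\mc D_{j-1}+\R k_j)\cup(\mc D_j+\R_+k_j)\,.
$$
Let $\Sigma_j$ be the plane $\{t={\rm const}\}$ through the midpoint of $[Z_{j-1},Z_j]$. The words ``below'' and ``above'' will refer to $t$.

\begin{lemma}\label{l:tubes}
If $\delta$ is small, there are balls $B_j$, with centre $Z_j$ and radius $C\delta r_j$, lying strictly between $\Sigma_j$ and $\Sigma_{j+1}$, such that:
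\begin{itemize}
\item[(i)] two different tubes can meet only if their lines are attached to a common vertex $Z_j$, and then only in $B_j$; the ball $B_j$ meets only the four tubes attached to $Z_j$;
\item[(ii)] the intersection of any three of these four tubes is contained in the fourth;
\item[(iii)] $\tau\geq c\,r_j$ on $\mc T(P_j^\pm)\cap\{t\geq0\}$ and on the part of $\mc T(L_j)$ which is not below $B_{j-1}$; if $j\equiv1\pmod3$, the same holds on all of $\mc T(L_j)\cap\{t\geq0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Two disjoint lines of indices $i\leq j$ are at distance at least $c\,r_j$. Indeed, by dilation we can assume $j\in\{1,2,3\}$. The line of index $i$ is a translate by $O(r_i)$ of an axis, and disjoint lines in $\R^3$ have positive distance, so Proposition \ref{p:net}(c) gives the claim. Since a tube of index $j$ lies within $O(\delta r_j)$ of its line, (i) follows.

In $B_j$ the tube $\mc T(L_{j+1})$ coincides with $\mc D_j+\R k_{j+1}$. So any two of $\mc T(P_j^+)$, $\mc T(P_j^-)$, $\mc T(L_{j+1})$ intersect exactly in $\mc D_j$, which is contained in all four tubes. This gives (ii). Statement (iii) follows from Proposition \ref{p:net}(d), from $\tau(Z_{j-1})>0$, from homogeneity, and from the monotonicity of $\tau$ along future null directions.
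\end{proof}

\subsection{A weighted energy estimate}

Fix $R>0$ and let $\mc R:=\{0\leq t\leq1,\ |x|<R,\ \tau>0\}$. For a small parameter $\veps>0$ we define on $\mc R$ a weight, a vector field and a norm on covectors:
$$
\omega:=\veps\prod_{p\in\mc V}\ell_p^{\,\nu+1}\,,\qquad X:=\sum_{p\in\mc V}\frac p{\ell_p}\,,\qquad
\|\xi\|^2:=\sum_{p\in\mc V}\frac{\xi(p)^2}{\ell_p^2}\,.
$$
The $\ell_p$ are bounded on $\mc R$ and $\mc V$ spans $\R^3$, so
\begin{equation}\label{est:norms}
c\,|\xi|\leq\|\xi\|\leq C\tau^{-1}|\xi|\,,\qquad|X|\leq C\tau^{-1}\,,\qquad\veps\,\tau^{6(\nu+1)}\leq C\omega\,,\qquad\omega\leq C\veps\,\tau^{\nu+1}\,.
\end{equation}
We always take $\veps$ so small that $\omega\leq\min(1,\tau)$.

\begin{prop}\label{p:energy}
Let $0<T\leq1$, and let $h^{ab}$ be a symmetric $\mc C^1$ tensor on $\mc R\cap\{t\leq T\}$ such that, for all covectors $\xi,\xi'$,
\begin{equation}\label{h:h}
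|h(\xi,\xi')|\leq C_0\,\veps\,\tau^2\,\|\xi\|\,\|\xi'\|\,,\qquad|(\d_ch)(\xi,\xi')|\leq C_0\,\tau\,\|\xi\|\,\|\xi'\|\,.
\end{equation}
There are $C,\g_0,\veps_0>0$, depending only on $C_0$, $R$, $\nu$ and $\mc V$, with the following property. If $\g\geq\g_0$ and $\veps\leq\veps_0$, every real $w\in\mc C^2$ with compact support in $\mc R\cap\{t\leq T\}$ satisfies
\begin{multline*}
\g^2\!\int_{t\leq T}\!\omega^{-2\g}\|dw\|^2\,dz+\int_{t=T}\!\omega^{-2\g}|dw|^2\,dx\\
\leq C\!\int_{t\leq T}\!\omega^{-2\g}\bigl|\Box w+h^{ab}\d_a\d_bw\bigr|^2dz+C\g\!\int_{t=0}\!\omega^{-2\g}\tau^{-1}|dw|^2\,dx\,.
\end{multline*}
\end{prop}

\begin{proof}
Let $g^{ab}$ be the sum of the inverse Minkowski metric and $h^{ab}$, and set
$$
\mathbb T^a_b:=g^{ac}\d_cw\,\d_bw-\tfrac12\,\delta^a_b\,g(dw,dw)\,.
$$
Since $\d_a\ell_p=-p_a$, we have $\d_a\log\omega=-(\nu+1)X_a$. A direct computation gives
\begin{align}
\omega^{2\g}\,\d_a\bigl(\omega^{-2\g}\,\mathbb T^a_bX^b\bigr)={}&\bigl(g^{ac}\d_a\d_cw+\d_ah^{ac}\,\d_cw\bigr)\,\d_Xw-\tfrac12(\d_Xh)(dw,dw)\label{eq:div}\\
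&+2\g(\nu+1)\,\mathbb T^a_bX_aX^b+\sum_{p\in\mc V}\ell_p^{-2}\,\mathbb T^a_b\,p_ap^b\,.\nonumber
\end{align}
We have $|\d_Xw|\leq C\|dw\|$. By \eqref{est:norms} and \eqref{h:h}, the terms containing derivatives of $h$ are bounded by $C\|dw\|^2$.

The flat tensor $\mathbb T_0(Y,Y')=\d_Yw\,\d_{Y'}w-\frac12\la Y,Y'\ra Q(w)$ is non-negative for future causal $Y,Y'$. For future null $p$ it satisfies
$$
\mathbb T_0(p,p)=(\d_pw)^2\,,\qquad\mathbb T_0(\d_t,p)\geq(\d_pw)^2/(2p^0)\,.
$$
In particular $\mathbb T_0(X,X)\geq\|dw\|^2$. If $Y=X$ or $Y=p/\ell_p$, the covector $Y_a$ has norm $\|\cdot\|$ at most $C\tau^{-2}$. Hence $\mathbb T^a_bY_aY^b$ differs from $\mathbb T_0(Y,Y)$ by at most $C\veps\|dw\|^2$. For small $\veps$, the second line of \eqref{eq:div} is therefore at least $\g\|dw\|^2$.

In the same way $-\mathbb T^0_bX^b=\mathbb T_0(\d_t,X)+O(\veps\tau\|dw\|^2)$, and
$$
\mathbb T_0(\d_t,X)\geq c\sum_{p\in\mc V}\frac{(\d_pw)^2}{\ell_p}\geq c'\bigl(\tau\|dw\|^2+|dw|^2\bigr)\,.
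$$
So $c|dw|^2\leq-\mathbb T^0_bX^b\leq C\tau^{-1}|dw|^2$. We multiply \eqref{eq:div} by $\g\,\omega^{-2\g}$ and integrate. For large $\g$, the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\section{Formal solutions}\label{s:formal}

In this section we solve \eqref{eq:P} in $\{t\geq0\}$ in the sense of formal series in $\veps$.

\subsection{The profile equations}

Set $\Theta_k:=e^{i\la k,z\ra/\veps}$, and denote by $k_L$ the wave vector of a line $L$ of the network.

\begin{defin}
A \emph{monomial} is an expression $a(z)\,\Theta_k$, where $k=\sum_Ln_Lk_L$ is a finite integer combination, $\sum_Ln_L$ is odd, and $a$ is smooth and supported in $\bigcap_{n_L\neq0}\mc T(L)$.

By Lemma \ref{l:tubes}, a non-zero monomial involves either one line, or several lines attached to one vertex. Its \emph{index} is that of this line or vertex. A \emph{profile} is a real sum of monomials containing finitely many of each index.
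\end{defin}

The product of an odd number of profiles is a profile. A monomial with $\la k,k\ra\neq0$ involves several lines, so it is supported in a ball $B_j$.

Consider a monomial with $\la k,k\ra=0$ which involves several lines attached to $Z_j$. By Lemma \ref{l:quartet}, $k=nk_{L}$ for one of the four lines $L$. The two representations of $k$ differ by an integer multiple of the relation $p_j+q_j-k_j-k_{j+1}=0$, so $n$ is odd. Moreover this multiple is not zero, so the other three lines are all involved. By Lemma \ref{l:tubes}(ii), $a$ is supported in $\mc T(L)$. Thus the harmonic $k=0$ never occurs, and the \emph{null part} of any profile $U$ has the form
\begin{equation}\label{eq:nullpart}
\sum_L\ \sum_{n\ {\rm odd}}U^{L,n}(z)\,\Theta_{nk_L}\,,\qquad{\rm supp}\,U^{L,n}\subset\mc T(L)\,.
\end{equation}

We look for $u\sim\veps^{3/2}U$, where $U=\sum_{m\geq0}\veps^mU_m$ and each $U_m=\sum_kU_{m,k}\Theta_k$ is a profile. The operator $D:=\veps\nabla$ acts on the coefficient of $\Theta_k$ as $ik+\veps\nabla$, and
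\begin{equation}\label{eq:PU}
\veps^{1/2}\,\mc P(\veps^{3/2}U)=\la D,D\ra U+\veps\,H\bigl(\veps\la DU,DU\ra\bigr)\,D^aU\,D^bU\,D_aD_bU\,.
\end{equation}
So $U$ is a formal solution if $U_0$ has only null harmonics and, for all $m\geq0$ and all $k$,
\begin{equation}\label{eq:Em}
-\la k,k\ra\,U_{m+1,k}+2i\,\d_kU_{m,k}+\Box U_{m-1,k}+\mc N_{m,k}=0\,.
\end{equation}
Here $U_{-1}=0$, and the profile $\mc N_m$ is the coefficient of $\veps^{m+1}$ in the last term of \eqref{eq:PU}. It equals
\begin{equation}\label{eq:Nm}
H_0\sum_{m_1+m_2+m_3=m}\mc B(U_{m_1},U_{m_2},U_{m_3})
\end{equation}
plus products of derivatives of coefficients of profiles $U_{m_i}$ with $\sum m_i\leq m-1$. The symmetric trilinear form $\mc B$ does not differentiate the coefficients, and it is given by
$$
\mc B(\Theta_a,\Theta_b,\Theta_c)=\tfrac13\bigl(\la a,b\ra\la a,c\ra+\la a,b\ra\la b,c\ra+\la a,c\ra\la b,c\ra\bigr)\,\Theta_{a+b+c}\,.
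$$
If $a,b,c$ and $a+b+c$ are null, the three scalar products have sum zero, so
\begin{equation}\label{eq:B}
\mc B(\Theta_a,\Theta_b,\Theta_c)=-\tfrac16\bigl(\la a,b\ra^2+\la b,c\ra^2+\la a,c\ra^2\bigr)\,\Theta_{a+b+c}\,.
\end{equation}
In particular $\mc B$ vanishes on parallel null vectors.

For non-null $k$, equation \eqref{eq:Em} defines $U_{m+1,k}$ in terms of $U_0,\dots,U_m$. For null $k$ it is a transport equation for $U_{m,k}$. We look for \emph{self-similar} solutions, meaning that
\begin{equation}\label{eq:ss}
U_{m,\Lambda k}(z)=\kappa_m\,U_{m,k}(8z)\,,\qquad\kappa_m:=8^{-1-\nu(m+3/2)}\,.
\end{equation}
The system \eqref{eq:Em} is invariant under the corresponding transformation, which is the symmetry $u\mapsto8^{-1}u(8\,\cdot)$ of \eqref{eq:P} combined with the change $\veps\mapsto8^{-\nu}\veps$.

\subsection{The pumps}

Fix $j\in\{1,2,3\}$ and write $(p,q,k,k')=(p_j,q_j,k_j,k_{j+1})$. We use the coordinates
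$$
y_1=\ell_p(z-Z_j)\,,\qquad y_2=\ell_q(z-Z_j)\,,\qquad y_3=\la e_j,z-Z_j\ra\,.
$$
The function $y_3$ is constant along $p$ and $q$. By \eqref{eq:products}, the derivatives of $(y_1,y_2)$ along $p$, $q$, $k$, $k'$ are respectively
\begin{equation}\label{eq:dy}
(0,s)\,,\qquad(s,0)\,,\qquad(s_1,s_2)\,,\qquad(s_2,s_1)\,.
\end{equation}

We take the part of index $j$ of $U_0$ to be $2\,{\rm Re}\,(A\,\Theta_p+B\,\Theta_q)$. By Lemma \ref{l:quartet} and \eqref{eq:B}, the null part of \eqref{eq:Em} for $m=0$ reduces to
$$
\d_pA=-iH_0s^2|B|^2A\,,\qquad\d_qB=-iH_0s^2|A|^2B\,.
$$
Choose non-negative $\chi,\psi\in\mc C^\infty_0(\R)$, with $\chi=1$ near $0$, $\psi(0)>0$ and ${\rm supp}\,\psi\subset[-\delta',\delta']$. For $K>0$ set $\Phi(y):=H_0K^2\int_{-\infty}^y\psi^2$. By \eqref{eq:dy}, a solution is
\begin{equation}\label{eq:AB}
\begin{aligned}
A&=K\,\psi(y_1)\,\chi(y_3)\,\exp\bigl(i\phi-is\,\chi(y_3)^2\,\Phi(y_2)\bigr)\,,\\
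B&=K\,\psi(y_2)\,\chi(y_3)\,\exp\bigl(i\phi-is\,\chi(y_3)^2\,\Phi(y_1)\bigr)\,.
\end{aligned}
\end{equation}
We fix the real constant $\phi$ by the condition
\begin{equation}\label{eq:phi}
-iH_0\,\exp\bigl(2i\phi-is\,\Phi(+\infty)\bigr)=|H_0|\,.
\end{equation}
If ${\rm supp}\,\chi$ and $\delta'$ are small, $A$ and $B$ are supported in their tubes. We fix such a $\chi$; the number $\delta'$ will be decreased once more below, independently of $K$. Relation \eqref{eq:ss} now defines $U_0$ for all indices. We denote by $\Omega_j\subset\mc D_j$ the support of the product $AB$ at the vertex $Z_j$.

For $m\geq1$, the equations for the null part of $U_m$ are linear. Its harmonics are coupled only through $3H_0\mc B(U_0,U_0,U_m)$, which in $B_j$ adds to a wave vector one of the vectors $0$, $\pm2p$, $\pm2q$, $\pm p\pm q$. By Lemma \ref{l:quartet}, and because $\mc B$ vanishes on parallel vectors, the only couplings between different null harmonics are the following:
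\begin{itemize}
\item the harmonics $\pm p,\pm q$ are coupled among themselves;
\item $k$ is coupled with $-k'$, and $-k$ with $k'$.
\end{itemize}
By \eqref{eq:B}, the homogeneous system for $S:=U_m^{L_j,1}$ and $I:=U_m^{L_{j+1},1}$ is
\begin{equation}\label{eq:SI}
\begin{aligned}
\d_kS&=-iH_0\Bigl(\bigl(s_1^2|A|^2+s_2^2|B|^2\bigr)S+s_*AB\,\overline I\Bigr)\,,\\
\d_{k'}I&=-iH_0\Bigl(\bigl(s_2^2|A|^2+s_1^2|B|^2\bigr)I+s_*AB\,\overline S\Bigr)\,,
\end{aligned}
\end{equation}
where $s_*:=(s^2+s_1^2+s_2^2)/2>0$.

\subsection{The transfer operator}

Let $\mc E_j$ be the space of continuous complex functions on $\Sigma_j$ supported in $\mc T(L_j)$. We also regard them as functions on $\R^3$ which are constant on the \emph{rays} parallel to $k_j$. Let $\mc E'_j\subset\mc E_j$ be the closed subspace of functions supported on the rays which meet $\Omega_{j-1}$.

For $j=1,2,3$ and $\sigma\in\mc E_j$, we solve \eqref{eq:SI} with $(S,I)=(\sigma,0)$ on $\Sigma_j$, by iterated integration along $k$ and $k'$, and we set $T_j\sigma:=I_{|\Sigma_{j+1}}$. This defines a bounded real-linear map $T_j:\mc E_j\to\mc E'_{j+1}$. The \emph{transfer operator} is
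$$
\mc M:\mc E_1\longrightarrow\mc E_1'\,,\qquad(\mc M\sigma)(z):=(T_3T_2T_1\sigma)(8z)\,.
$$

\begin{lemma}\label{l:smooth}
For every integer $n\geq0$, $\mc M$ is bounded from $\mc E_1\cap\mc C^n$ to $\mc C^{n+1}$. In particular it is compact on $\mc E_1$.
\end{lemma}

\begin{proof}
System \eqref{eq:SI} has smooth coefficients, so $\mc C^n$ data and $\mc C^n$ sources give $\mc C^n$ solutions. Let $\sigma\in\mc C^n$ and consider the system at $Z_1$. Its first equation shows that $\d_{k_1}S\in\mc C^n$. Differentiating the second equation along $k_1$, we get a transport equation for $\d_{k_1}I$ with $\mc C^n$ source and zero data. So $\d_{k_1}T_1\sigma\in\mc C^n$.

The same argument at $Z_2$ gives $\d_{k_2}T_2T_1\sigma\in\mc C^n$. Differentiating the whole system at $Z_2$ along $k_1$ gives $\d_{k_1}T_2T_1\sigma\in\mc C^n$. Finally $\d_{k_3}T_2T_1\sigma=0$. As $k_1,k_2,k_3$ form a basis, $T_2T_1\sigma\in\mc C^{n+1}$, with the corresponding bound, and $T_3$ preserves this regularity.
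\end{proof}

\begin{lemma}\label{l:pos}
If $\delta'$ is small enough, independently of $K$, then $T_j$ is antilinear on $\mc E'_j$, depends continuously on $K$ in the operator norm, and tends to $0$ as $K\to0$. For $0\leq\sigma\in\mc E_j'$,
$$
T_j\sigma\geq K^2\,T_j^0\sigma\geq0\,,\qquad\mbox{where}\quad(T_j^0\sigma)(z):=\int_\R(c_j\,\sigma)(z+\theta k_{j+1})\,d\theta
$$
and $c_j:=|H_0|\,s_*\,\psi(y_1)\,\psi(y_2)$.
\end{lemma}

\begin{proof}
The set $\Omega_{j-1}$ lies within $O(\delta')$ of the line $Z_{j-1}+\R e_{j-1}$, and the prism $\Pi:=\{|y_1|,|y_2|\leq\delta'\}$ lies within $O(\delta')$ of $Z_j+\R e_j$. By Proposition \ref{p:net}(b), these two lines project to transversal lines in $\R^3/\R k_j$. So a ray which meets both $\Omega_{j-1}$ and $\Pi$ is within $O(\delta')$ of $L_j$. Rays which miss $\Pi$ do not contribute to $I$. Multiplying $\sigma$ by a fixed cut-off function, we may therefore assume that it is supported within $O(\delta')$ of $L_j$.

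Consider first the system \eqref{eq:SI} with $\chi$ replaced by $1$. Its solution is supported on broken rays which start from ${\rm supp}\,\sigma$, alternate between the directions $k$ and $k'$, and break only in $\Pi$. By \eqref{eq:dy}, both $y_1$ and $y_2$ increase at a positive rate along them. Hence they meet $\{|y_1|\leq\delta'\}\cup\{|y_2|\leq\delta'\}$ only within $O(\delta')$ of $Z_j$, where $\chi(y_3)=1$ if $\delta'$ is small. Outside this union the coefficients of both systems vanish. So the solution of the modified system is also the solution of the true one.

For the modified system we set
$$
S=\widetilde S\,e^{-i(s_1\Phi(y_1)+s_2\Phi(y_2))}\,,\qquad
I=\widetilde I\,e^{-i(s_2\Phi(y_1)+s_1\Phi(y_2)-s\Phi(+\infty))}\,.
$$
Then $\widetilde S=S$ on $\Sigma_j$ and $\widetilde I=I$ on $\Sigma_{j+1}$. By \eqref{eq:dy} this substitution removes the diagonal terms. Since $s_1+s_2=s$, it also cancels the variable phase of $AB$ in \eqref{eq:AB}. Using \eqref{eq:phi}, we obtain
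$$
\d_k\widetilde S=K^2c_j\,\overline{\widetilde I}\,,\qquad\d_{k'}\widetilde I=K^2c_j\,\overline{\widetilde S}\,.
$$
Iteration expresses $T_j\sigma$ as a norm convergent power series in $K^2$, whose coefficients are positive operators applied to $\overline\sigma$. Its first term is $K^2T_j^0\overline\sigma$.
\end{proof}

\begin{prop}\label{p:eigen}
For every $\varrho>0$ one can choose $K$ so that $\lim_n\|\mc M^n\|_{\mc E_1\to\mc E_1}^{1/n}=\varrho$, and $\mc M\sigma_*=\varrho\,\sigma_*$ for some smooth real function $\sigma_*\in\mc E_1$, $\sigma_*\not\equiv0$.
\end{prop}

\begin{proof}
Let $\varrho(K)$ be the spectral radius of $\mc M$ on the real functions of $\mc E_1'$. Since $\mc M$ maps $\mc E_1$ into $\mc E_1'$ and is antilinear there, $\varrho(K)$ is the limit in the statement. The spectral radius is continuous on the set of compact operators. So $\varrho(K)$ is continuous, and it tends to $0$ with $K$.

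Let $0\leq\sigma\in\mc E_1'$ be positive on $L_1$. Since $c_1>0$ near $Z_1$, the function $T_1^0\sigma$ is positive on the rays $L_2+\theta k_1$ for small $\theta$. Next, $T_2^0T_1^0\sigma$ is positive on the rays $L_3+\theta k_1+\theta'k_2$ for small $\theta,\theta'$, which fill a neighbourhood of $L_3$. Hence $(T_3^0T_2^0T_1^0\sigma)(8\,\cdot)$ is positive on a neighbourhood of $L_1$ which does not depend on $\sigma$.

We can choose $\sigma$ with support inside this neighbourhood, because $Z_0$ is interior to $\Omega_0$. Lemma \ref{l:pos} then gives $\mc M\sigma\geq cK^6\sigma$, with $c>0$ independent of $K$. By positivity $\varrho(K)\geq cK^6$, so $\varrho(K)$ takes every positive value.

By the Krein--Rutman theorem \cite{KR}, if a compact positive operator on a Banach lattice has positive spectral radius, that radius is an eigenvalue. The eigenfunction is smooth by Lemma \ref{l:smooth}.
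\end{proof}

\subsection{Profiles of all orders}

Fix an integer $l\geq6$ and set $m_0:=2l$. We choose $K$ and $\sigma_*$ by Proposition \ref{p:eigen}, with $\varrho=1/\kappa_{m_0}$.

\begin{prop}\label{p:formal}
There is a self-similar formal solution $(U_m)_{m\geq0}$, depending polynomially on a real parameter $\zeta$, such that:
\begin{itemize}
\item[(i)] for $m<m_0$, $U_m$ involves only pump lines and does not depend on $\zeta$;
\item[(ii)] on $\Sigma_1\cap\mc T(L_1)$ one has $U_{m_0}=2\zeta\,\sigma_*\,{\rm Re}\,\Theta_{k_1}$;
\item[(iii)] the coefficients $U_m^{L_j,n}$ vanish below $B_{j-1}$, and the coefficients $U_m^{P_j^\pm,n}$ do not depend on $\zeta$ below $B_j$;
\item[(iv)] the coefficient of each monomial of $U_m$ is $O((1+t)^m)$, and so are all its derivatives.
\end{itemize}
\end{prop}

\begin{proof}
We have already defined $U_0$. Let $m\geq1$ and suppose $U_0,\dots,U_{m-1}$ known. The non-null part of $U_m$ is given by \eqref{eq:Em} at order $m-1$. Its null part has to solve the linear system described above, with a known self-similar source of the form \eqref{eq:nullpart}. Only finitely many harmonics on each line have a non-zero source, and each is coupled with finitely many others. Sources and coupling terms are supported in the right tubes, and integration along the rays of a tube, in the direction of increasing $t$, stays in that tube.

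We solve for the pump harmonics with zero data on $\{t=0\}$. Below $B_j$ the equations on a pump line involve that line only, so their solution there does not depend on $\zeta$. For $|n|\geq3$, the coefficient $U_m^{L_j,n}$ satisfies a scalar transport equation, which we solve with zero data on $\Sigma_{j-1}$. All these solutions are self-similar, by uniqueness.

It remains to find the coefficients $U_m^{L_j,1}$. Let $\sigma_j\in\mc E_j$ be their traces on $\Sigma_j$. We solve the inhomogeneous version of \eqref{eq:SI} with data $(\sigma_j,0)$ on $\Sigma_j$. This defines $U_m^{L_j,1}$ above $\Sigma_j$ and $U_m^{L_{j+1},1}$ up to $\Sigma_{j+1}$. The pieces fit together smoothly if the traces are smooth and $\sigma_{j+1}=T_j\sigma_j+\rho_j$, where $\rho_j\in\mc E_{j+1}$ is the smooth contribution of the source. We impose this for $j=1,2,3$, and extend by \eqref{eq:ss}. The extension is consistent if $\sigma_1=\kappa_m\sigma_4(8\,\cdot)$, that is, if
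\begin{equation}\label{eq:loop}
\sigma_1-\kappa_m\,\mc M\sigma_1=\rho\,,
\end{equation}
where $\rho\in\mc E_1$ is known and smooth.

For $m\leq m_0$, by induction the source contains no signal harmonics, so $\rho=0$. We take $\sigma_1=0$ if $m<m_0$, and $\sigma_1=\zeta\sigma_*$ if $m=m_0$. For $m>m_0$ we have $\kappa_m\varrho<1$. Then the Neumann series solves \eqref{eq:loop} in $\mc E_1$, and the solution is smooth by Lemma \ref{l:smooth}. This gives (i), (ii) and (iii).

Finally, on the part of a tube which lies above its last ball, all harmonics are parallel, so \eqref{eq:Nm} vanishes. By induction, the source for $U_m$ is there a polynomial in $t$ of degree at most $m-1$, whose coefficients are smooth compactly supported functions of the ray. Hence $U_m$ is such a polynomial of degree at most $m$. This proves (iv).
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We truncate both the series and the network, correct the result to a smooth exact solution, and let the number of vertices tend to infinity. All constants in this section are independent of $\veps$, of $j$, of $\zeta\in[0,1]$ and of the number of vertices. They are also independent of the order $J$ of the truncation, unless they are denoted by $C_J$.

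\subsection{Approximate solutions}

For $N\geq1$ we keep the vertices $Z_j$ with $1-3N\leq j\leq0$ and the lines attached to them. On $L_1$ above $\Sigma_1$, and on $L_{1-3N}$ below $\Sigma_{1-3N}$, we redefine the profiles by solving \eqref{eq:Em} on that line alone, with the same traces on the plane. As in the last part of the previous proof, these continuations are polynomials of degree at most $m$ along the rays. They vanish for $m<m_0$, and the backward ones are rescalings of each other. We thus get a formal solution in $\{t\geq0\}$ with finitely many monomials of each order. We set
$$
v=v_N^\zeta:=\sum_{m=0}^J\veps^{m+3/2}\,U_m=v'+v''\,,
$$
where $v'$ contains the terms with $m<m_0$. Note that $v'$ depends neither on $J$ nor on $\zeta$.

From now on $0\leq t\leq1$. We fix $R$ so that all tubes of index $j\leq1$ lie in $\{|x|\leq R-2\}$ for these times. By Lemma \ref{l:tubes}(iii) and Proposition \ref{p:formal}(iii),
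\begin{equation}\label{est:supp}
\tau\geq c\,r_j\quad\mbox{on the support of the terms of index }j\,.
\end{equation}
Let us introduce the local small parameter and the local frequency,
$$
\veps_j:=\veps\,r_j^\nu\,,\qquad\lambda_j:=(r_j\veps_j)^{-1}\,.
$$
By \eqref{eq:ss} and Proposition \ref{p:formal}(iv), a monomial $a\,\Theta_k$ of $U_m$ of index $j$ satisfies
\begin{equation}\label{est:mono}
\veps^{m+3/2}\,|\d^\beta a|\leq C_{m,\beta}\;r_j^{1-|\beta|}\,\veps_j^{3/2}\,\bigl(\veps_j(1+t/r_j)\bigr)^m\,,\qquad|k|/\veps\leq C_m\lambda_j\,.
\end{equation}
Since $\nu\geq3$ and $r_j\leq2$, we also have
\begin{equation}\label{est:small}
\veps_j(1+t/r_j)\leq3\,\veps_j/r_j\leq C\lambda_j^{-1/2}\,.
\end{equation}
So the part $v_j''$ of index $j$ of $v''$ has $\mc C^l$ norm at most $C_J\,\veps_j^{1/2}\lambda_j^{-1}$. If $\veps$ is small, depending on $J$, we obtain
\begin{equation}\label{est:vj}
\|v_j''\|_{\mc C^l}\leq\lambda_j^{-1}\,,\qquad
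\|v_j'\|_{\mc C^{1,\alpha}}\leq C\veps_j^{1/2}\lambda_j^\alpha=C\,\veps^{1/2-\alpha}\,r_j^{\nu/2-(\nu+1)\alpha}\,.
\end{equation}
By \eqref{eq:nu}, both bounds are summable over $j\leq1$, and the sums tend to $0$ with $\veps$.

\begin{lemma}\label{l:app}
Set $\hat\veps:=\veps\tau^\nu$. Given $\Gamma>0$, if $J$ is large and then $\veps$ is small, the following estimates hold on $\mc R$, with $C$ independent of $\Gamma$ and $J$:
\begin{align}
&|\xi(\nabla v)|\leq C\,\hat\veps^{1/2}\tau\,\|\xi\|\,,\qquad|\xi(\nabla\d_cv)|\leq C\,\hat\veps^{-1/2}\|\xi\|&&\mbox{for all covectors }\xi\,,\label{est:null}\\
&|\d^\beta\nabla v|\leq C\,\omega^{-|\beta|}&&\mbox{for }|\beta|\leq5\,,\label{est:high}\\
&|\d^\beta\mc P(v)|\leq\omega^\Gamma&&\mbox{for }|\beta|\leq4\,.\label{est:res}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{est:supp} and \eqref{est:vj}, the derivatives of $v''$ up to order $6$ are $O(\hat\veps\tau)$. So $v''$ satisfies \eqref{est:null} and \eqref{est:high}.

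The function $v'$ is supported in the pump tubes. On a tube of index $j$, parallel to $p\in\mc V$, we have $c\,r_j\leq\tau\leq\ell_p\leq Cr_j$. So $\hat\veps$ is comparable to $\veps_j$ and $\lambda_j\leq C/\omega$. Moreover $|\d^\beta\nabla v'|\leq C\veps_j^{1/2}\lambda_j^{|\beta|}$ by \eqref{est:mono}, which proves \eqref{est:high}.

In $B_j$ all the $\ell_{p'}$, $p'\in\mc V$, are comparable to $r_j$. So $|\xi|\leq Cr_j\|\xi\|$ there, and \eqref{est:null} follows. In the rest of the tube all wave vectors are parallel to $p$. Hence $\nabla v'=\varphi\,p+Y$, where, for $|\beta|\leq1$,
$$
|\d^\beta\varphi|\leq C\veps_j^{1/2}\lambda_j^{|\beta|}\,,\qquad|\d^\beta Y|\leq C\veps_j^{3/2}\lambda_j^{|\beta|}\,.
$$
Since $|\xi(p)|\leq Cr_j\|\xi\|$ and $\veps_j|\xi|\leq Cr_j\|\xi\|$, we get \eqref{est:null} again.

For \eqref{est:res}, we rescale a tube or ball of index $j$ to unit size by \eqref{eq:ss}. This replaces $\veps$ by a number comparable to $\veps_j$. With the exponentials frozen, the right-hand side of \eqref{eq:PU} for the truncated series is a smooth function of the small parameter. Its Taylor coefficients up to order $J$ vanish by \eqref{eq:Em}. By Proposition \ref{p:formal}(iv), the remainder is $O\bigl((\veps_j(1+t/r_j))^{J+1}\bigr)$, and so are its derivatives with respect to the rescaled variables and to the phases. Using \eqref{est:small}, we find
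$$
|\d^\beta\mc P(v)|\leq C_J\,\lambda_j^{1+|\beta|-(J+1)/2}\,.
$$
On the support of the terms of index $j$ we have $\omega\geq c\lambda_j^{-6}$, by \eqref{est:norms} and \eqref{est:supp}. So it is enough to take $J\geq\max(m_0,12\Gamma+12)$, and then $\veps$ small.
\end{proof}

\subsection{Exact solutions}

We use the following classical facts about \eqref{eq:P} (see \cite[Section 6.4]{Ho} and \cite[Chapter I]{So}). Data in $\mc C^\infty_0$ with small gradient give a unique smooth local solution. It continues as long as $du$ stays small and the second derivatives stay bounded. It vanishes outside the set of points which can be reached from the support of its data at speed at most $1$.

\begin{prop}\label{p:exact}
There are $\g\geq m_0+4$ and $J$ with the following property. For all small $\veps$, all $N$ and all $\zeta\in[0,1]$, the solution $u=u_N^\zeta$ of \eqref{eq:P} with the same Cauchy data as $v=v_N^\zeta$ is smooth on $[0,1]\times\R^2$. The difference $w:=u-v$ has compact support in $\mc R$, and
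\begin{equation}\label{est:w}
|\d^\beta w|\leq\tfrac12\,\omega^{\g-2}\qquad\mbox{for }1\leq|\beta|\leq3\,.
\end{equation}
\end{prop}

\begin{proof}
We will choose $\g$ in terms of the constants in \eqref{est:null} and \eqref{est:high}. Then we apply Lemma \ref{l:app} with $\Gamma=\g+40$, which fixes $J$, and finally we take $\veps$ small.

The support of $v$ lies in $\{\tau\geq c\,r_{1-3N}\}$, and $\tau$ does not decrease along future causal directions. So, as long as $u$ exists, $w$ is supported in a fixed compact subset of $\mc R$.

Write $G^{ab}(du):=H(Q(u))\,\d^au\,\d^bu$. Then
\begin{equation}\label{eq:w}
\Box w+h^{ab}\d_a\d_bw+\mathsf b^c\d_cw=-\mc P(v)\,,
\end{equation}
where
$$
h:=G(du)\,,\qquad\mathsf b^c:=\d_a\d_bv\int_0^1\frac{\d G^{ab}}{\d(\d_cu)}(dv+\theta\,dw)\,d\theta\,.
$$

\emph{Initial values.} At $t=0$, the derivatives of $w$ containing at most one time derivative vanish. The others are computed from \eqref{eq:w} and its derivatives, by induction on the total order and, for a given order, on the number of time derivatives. By \eqref{est:res}, the second derivatives are $O(\omega^\Gamma)$. By \eqref{est:high}, each further order costs at most a factor $C\omega^{-5}$. Hence
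\begin{equation}\label{est:init}
|\d^\beta w(0,\cdot)|\leq C\,\omega^{\Gamma-15}\qquad\mbox{for }|\beta|\leq5\,.
\end{equation}
In particular, on some interval $[0,T]$ with $0<T\leq1$, we have
\begin{equation}\label{h:boot}
|\d^\beta w|\leq\omega^5\qquad\mbox{for }1\leq|\beta|\leq3\,.
\end{equation}
We show that \eqref{h:boot} implies \eqref{est:w} on the same interval.

\emph{The coefficients.} Since $\omega\leq C\hat\veps\tau$, estimate \eqref{est:null} holds for all the functions $v+\theta w$, $0\leq\theta\leq1$. By \eqref{est:norms}, their gradients are $O(\hat\veps^{1/2})$ and their second derivatives are $O(\hat\veps^{-1/2}\tau^{-1})$. It follows that $h=H(Q(u))\,\nabla u\otimes\nabla u$ satisfies \eqref{h:h}. Moreover, with $\varphi=v+\theta w$,
$$
\xi(\mathsf b)=2\int_0^1\Bigl(H\,\d^a\varphi\;\xi(\nabla\d_av)+H'\,\xi(\nabla\varphi)\,\d^a\varphi\,\d^b\varphi\,\d_a\d_bv\Bigr)d\theta\,,
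$$
so $|\xi(\mathsf b)|\leq C\|\xi\|$.

\emph{The differentiated equation.} Apply $\d^\beta$ to \eqref{eq:w}, with $|\beta|=n\leq4$. Consider first the term $\mathsf b^c\d_c\d^\beta w$ and the terms in which exactly one derivative falls on $h$. By the bounds just proved, and since $\|dz^a\|\leq C/\tau$, they are at most $C\sum_{|\beta'|=n}\|d\d^{\beta'}w\|$.

Every other commutator term is the product of a derivative of $w$ of order between $1$ and $n$ with a derivative of $h$ or $\mathsf b$ of some order $i\leq n$. In the expansion of the latter, at most one factor is a derivative of $w$ of order greater than $3$. So, by \eqref{est:high} and \eqref{h:boot}, it is bounded by
$$
C\,\omega^{-5}\Bigl(1+\sum_{3\leq|\beta'|\leq i}|d\d^{\beta'}w|\Bigr)\,.
$$
The sum is present only if $i\geq3$. In that case the first factor has order at most $3$, and is bounded by $\omega^5$. Altogether,
\begin{equation}\label{est:comm}
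\bigl|(\Box+h^{ab}\d_a\d_b)\,\d^\beta w\bigr|\leq\omega^\Gamma+C\sum_{|\beta'|=n}\|d\d^{\beta'}w\|+C\,\omega^{-5}\sum_{|\beta'|<n}\|d\d^{\beta'}w\|\,,
\end{equation}
with $C$ independent of $\g$ and $J$.

\emph{The energy estimate.} We apply Proposition \ref{p:energy} to $\d^\beta w$ with the exponent $\g+5(4-|\beta|)$, and we sum over $|\beta|\leq4$. This choice of exponents compensates the factor $\omega^{-5}$. So both sums in \eqref{est:comm} are absorbed by the left-hand side if $\g$ is large, and this fixes $\g$. Since $\Gamma=\g+40$, the source $\omega^\Gamma$ and the initial values \eqref{est:init} contribute at most $C\veps^2$. Thus, for all $t\leq T$,
$$
\sum_{1\leq|\beta|\leq5}\bigl\|\omega^{-\g}\,\d^\beta w(t,\cdot)\bigr\|_{L^2}\leq C\veps\,.
$$
The derivatives of $\omega^{2-\g}$ of order at most $2$ are $O(\omega^{-\g})$. The embedding $H^2(\R^2)\subset L^\infty$ then gives $|\d^\beta w|\leq C\veps\,\omega^{\g-2}$ for $1\leq|\beta|\leq3$. For small $\veps$ this is \eqref{est:w}.

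Estimate \eqref{est:w} strictly improves \eqref{h:boot}, and $\omega$ is bounded below on the support of $w$. So, by continuity, \eqref{est:w} holds as long as $u$ exists and $t\leq1$. It keeps $du$ small and the second derivatives of $u$ bounded. Hence $u$ exists up to $t=1$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $\veps$ so small that Proposition \ref{p:exact} applies and that, by \eqref{est:vj} and \eqref{est:w}, $\|u_N^\zeta\|_{\mc C^{1,\alpha}}\leq\eta$ for all $N$ and $\zeta$.

The terms of $v_N^\zeta$ of index $j>1-3N$ do not depend on $N$. By \eqref{est:vj}, $v_N^\zeta$ converges in $\mc C^{1,\alpha}$ to a function $v^\zeta$. For fixed $\zeta$, the functions $u_N^\zeta-v_N^\zeta$ are bounded in $\mc C^3$, so a subsequence converges in $\mc C^2$. Its limit $w^\zeta$ has zero Cauchy data, and $|dw^\zeta|\leq\omega^{\g-2}$ on $\mc R$. Set
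$$
u^\zeta:=v^\zeta+w^\zeta\,.
$$
This is a limit in $\mc C^{1,\alpha}$ of smooth solutions, hence a weak solution, and (ii) holds. The series $\sum v_j''$ converges in $\mc C^l$, and the series $\sum v_j'$ is locally finite outside the rays $\R_+p$, $p\in\mc V$. This gives (i).

By Proposition \ref{p:formal}(iii), only the pumps contribute to the Cauchy data of $v^\zeta$, and their contribution does not depend on $\zeta$. The part of index $j$ of the data is smooth and supported in $\{|x|\leq Cr_j\}$. So all the $u^\zeta$ have the same data, which are smooth outside the origin.

It remains to prove (iii). Let $j=1-3n$, and consider the set $\Sigma_j\cap\mc T(L_j)$, which lies within $O(r_j)$ of the origin. There, by Proposition \ref{p:formal}(ii), \eqref{eq:ss} and \eqref{est:mono},
$$
\nabla v^\zeta(z)=-2\zeta\,\bigl(2^{-\nu}\veps_j\bigr)^{m_0+1/2}\,\sigma_*(8^nz)\,\sin\bigl(\la k_j,z\ra/\veps\bigr)\,k_1+O\bigl(\veps_j^{m_0+3/2}\bigr)\,.
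$$
On the same set $|dw^\zeta|\leq\omega^{m_0+2}\leq C\veps_j^{m_0+2}$. The sine oscillates on the scale $r_j\veps_j$, whereas $\sigma_*(8^n\cdot)$ varies on the scale $r_j$. So, for large $n$,
$$
\sup_{\Sigma_j\cap\mc T(L_j)}\bigl|du^\zeta-du^{\zeta'}\bigr|\geq\veps_j^{m_0+1/2}\,\bigl(c\,|\zeta-\zeta'|-C_J\,\veps_j\bigr)\,.
$$
Since $\veps_j\to0$ as $n\to\infty$, the right-hand side is positive for all large $n$ when $\zeta\neq\zeta'$.
\end{proof}

\section{On continuous dependence and related equations}\label{s:cons}

The construction also gives a statement about smooth solutions alone. It shows that a bound in $\mc C^{1,\alpha}$, $\alpha<1/2$, implies no form of continuous dependence with a finite loss of derivatives.

\begin{thm}\label{th:dep}
Assume \eqref{h:F}, and let $0<\alpha<1/2$, $\eta>0$ and $l\geq6$ be an integer. There are two sequences $(u_N)$, $(\tilde u_N)$ of smooth solutions of \eqref{eq:main} on $[0,1]\times\R^2$, supported in a fixed compact set and with $\mc C^{1,\alpha}$ norms at most $\eta$, such that
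$$
\|(u_N-\tilde u_N)(0,\cdot)\|_{\mc C^l}+\|\d_t(u_N-\tilde u_N)(0,\cdot)\|_{\mc C^{l-1}}\longrightarrow0\,,
$$
while $u_N-\tilde u_N$ converges uniformly to a non-zero function.
\end{thm}

\begin{proof}
Take $u_N^1$ and $u_N^0$, along a subsequence on which both converge. Their data differ only by the terms carried by the line $L_{1-3N}$. By \eqref{est:mono} and \eqref{est:small}, these have $\mc C^l$ norm $O(\lambda_{1-3N}^{-1})$, which tends to $0$. The limits differ by Theorem \ref{th:main}(iii).
\end{proof}

Finally, \eqref{eq:main} is an exact reduction of several larger systems, which inherit the result. In the next statement the solutions are independent of the additional space variables, so they are compactly supported only in $(x_1,x_2)$.

\begin{coroll}
Let $0<\alpha<1/2$. In each of the following cases there are arbitrarily small data with a continuum of weak solutions, all of which are strong limits of smooth solutions:
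\begin{itemize}
\item[(i)] timelike minimal graphs of class $\mc C^{1,\alpha}$ in Minkowski space, in any space dimension $d\geq2$ and any codimension;
\item[(ii)] fields $(E,B)$ of class $\mc C^\alpha$ in Born--Infeld electrodynamics in $\R^{1+3}$. More generally, this holds for any smooth Lagrangian $\mc L\bigl(|B|^2-|E|^2,(E\cdot B)^2\bigr)$ whose first and second derivatives with respect to the first argument do not vanish at the origin.
\end{itemize}
\end{coroll}

\begin{proof}
For (i), take the graph of $(u^\zeta(t,x_1,x_2),0,\dots,0)$, with $F(Q)=(1+Q)^{-1/2}$.

For (ii), take the potential $u(t,x_1,x_2)\,dx_3$, that is, $E=(0,0,-\d_tu)$ and $B=(\d_2u,-\d_1u,0)$. Then $E\cdot B=0$ and $|B|^2-|E|^2=Q(u)$. The field equations reduce to \eqref{eq:main} with $F(Q)=\frac{d}{dQ}\mc L(Q,0)$, which satisfies \eqref{h:F}. The Born--Infeld case is $\mc L(Q,P)=\sqrt{1+Q-P}$.
\end{proof}

\end{document}
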